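\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathbb W}
\newcommand{\bI}{\mathbf I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tilW}{\widetilde W}
\newcommand{\xch}{\mathbb X^*}
\newcommand{\xcoch}{\mathbb X_*}
\newcommand{\upH}{\mathrm H}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
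\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spe}{sp}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\title[The doubled spherical part of the Springer action]{The doubled spherical part of the affine Springer action, in equal and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14M15, 20F55, 20G25, 14G45}

\begin{document}

\begin{abstract}
The affine Weyl group and the Chern classes of the tautological line bundles generate an algebra acting on the homology of affine Springer fibers. For a split group its center is the ring of diagonal invariants $(\ZZ[\xcoch(T)]\otimes\Sym\xch(T))^W$. We show that this whole ring acts through the centralizer, by an explicit formula, on ordinary and on equivariant homology. The degree zero part of the statement is the conjecture of Goresky--Kottwitz--MacPherson and Bezrukavnikov--Varshavsky studied by Yun.

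The formula holds with integral coefficients, for every semisimple element, for ramified groups, and over $p$-adic fields as well as over fields of Laurent series. The proof is local.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a complete discretely valued field with ring of integers $\cO$, uniformizer $\varpi$ and algebraically closed residue field $k$. We allow both $F=k((\varpi))$ and fields of mixed characteristic. Let $G$ be a connected reductive group over $F$ with Lie algebra $\mathfrak g$. Let $\bI$ be an Iwahori subgroup and $\Fl=LG/\bI$ the affine flag variety; in mixed characteristic this is the Witt vector version of \cite{Zhu,BS}. Following Kazhdan and Lusztig \cite{KL}, the {\em affine Springer fiber} of $\gamma\in\mathfrak g(F)$ is
\[
\Spr_\gamma=\{g\bI\in\Fl\mid \Ad(g^{-1})\gamma\in\Lie\bI\}.
\]
For $\gamma\in G(F)$ one uses the condition $g^{-1}\gamma g\in\bI$. We treat the two cases together. In the Lie algebra case we assume that the reduction of a maximal split torus has regular elements in its Lie algebra. This is used to define the Springer action, and is automatic if $\mathrm{char}(k)\ne2$ (see \S\ref{ss:G}).

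Suppose first that $G$ is split with maximal torus $T$ and Weyl group $W$, that $F=k((\varpi))$, and that $\gamma\in\mathfrak g(F)$ is regular semisimple with centralizer $S$. Then $\upH_*(\Spr_\gamma,\Ql)$ carries two commuting actions: Lusztig's action \cite{Lu} of $\tilW=\xcoch(T)\rtimes W$, and the action of the component group $\pi_0(LS)$. There is a canonical homomorphism $\sigma_S$ from the center $\Ql[\xcoch(T)]^W$ of $\Ql[\tilW]$, called the {\em spherical part}, to $\Ql[\pi_0(LS)]$.

\begin{conj}[Goresky--Kottwitz--MacPherson, Bezrukavnikov--Varshavsky; see \cite{Yun}]\label{conj}
The spherical part acts on the homology and on the compactly supported cohomology of $\Spr_\gamma$ through $\sigma_S$.
\end{conj}

When $\mathrm{char}(k)$ is zero or exceeds twice the Coxeter number, Yun \cite{Yun} proved the conjecture for compactly supported cohomology, and for homology after passing to the graded pieces of a filtration. His result was carried over to elements of the group in \cite{BKV,BV}, where it is the main input in proofs of stability. The argument goes through the Hitchin fibration of a projective curve. It is therefore unavailable for $p$-adic fields, for which affine Springer theory has recently been developed in \cite{NV}.

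The group $\tilW$ is only part of the symmetry. The Chern classes of the line bundles attached to characters of $\bI$ also act. Together with $\tilW$ they generate the trigonometric double affine Hecke algebra with all parameters equal to zero (cf.\ \cite{Va,OY}). For split $G$ its center is the ring of diagonal invariants
\[
\cZ=\big(\ZZ[\xcoch(T)]\otimes\Sym\xch(T)\big)^W,
\]
which we call the {\em doubled spherical part}. We put $\xch(T)$ in degree $2$, so that the spherical part is the degree zero piece $\cZ^0$. The ring $\cZ$ has rank $\#W$ over the subring generated by $\cZ^0$ and $(\Sym\xch(T))^W$. In this paper we determine the action of all of $\cZ$.

We return to arbitrary $F$ and $G$. Let $A$ be a maximal split torus, $T$ its centralizer, $W$ the absolute Weyl group and $\tilW$ the Iwahori--Weyl group. Define $\cZ$ by the formula above and put
\[
\HH=\Sym\xch(A)\rtimes\tilW.
\]
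We construct the action of $\HH$ in this generality in \S\ref{s:loc}. Let $\Gamma=\Gal(F^s/F)$. Let $S\subset G$ be a maximal $F$-torus and $S_0\subset S$ a split subtorus, possibly trivial. Conjugating $T$ to $S$ over $F^s$, we can write any $z\in\cZ$ canonically as $z=\sum_{\mu\in\xcoch(S)}f_\mu e^\mu$ with $f_\mu\in\Sym\xch(S)$. Let $\bar\mu$ be the image of $\mu$ in $\xcoch(S)_\Gamma=\pi_0(LS)$, and define
\begin{equation}\label{sigma}
\sigma_S(z)=\sum_\mu f_\mu|_{S_0}\cdot\bar\mu\ \in\ \Sym\xch(S_0)\otimes\ZZ[\pi_0(LS)].
\end{equation}
For $(S,S_0)=(T,A)$ this formula gives a homomorphism $r$ from $\cZ$ to the center of $\HH$. If $G$ is split, $r$ is an isomorphism onto the center.

\begin{theorem}[Main Theorem]\label{th:main}
Let $\gamma$ be any element of $S(F)$ or of $(\Lie S)(F)$. Let $\ell$ be a prime invertible in $k$ and $M$ a $\ZZ_\ell$-module. For every $z\in\cZ$, the elements $r(z)$ and $\sigma_S(z)$ induce the same operator on the equivariant homology $\upH^{S_0}_*(\Spr_\gamma,M)$.

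If $\gamma$ is regular and $S_0=1$, they also induce the same operator on $\upH^*_c(\Spr_\gamma,M)$.
\end{theorem}

In particular, every element of $\cZ$ of positive degree acts by zero on $\upH_*(\Spr_\gamma,M)$. Both $G$ and $S$ may be wildly ramified, and $\ell$ may divide $\#W$. The theorem follows from an identity of cohomological correspondences, \eqref{final} below. In degree zero we deduce:

\begin{cor}\label{c:center}
For all $F$, $G$, $S$, $\gamma$ and $M$ as above, every central element $z$ of $\ZZ[\tilW]$ acts on $\upH_*(\Spr_\gamma,M)$ as an element of $\ZZ[\pi_0(LS)]$. If $G$ is split, this element may be taken to be $\sigma_S(z)$.
\end{cor}

To see what the higher degrees add, let $G$ be split and $M=\Ql$. Put $T^\vee=\Spec\Ql[\xcoch(T)]$ and $\mathfrak h=\xcoch(T)\otimes\Ql$, so that $\cZ\otimes\Ql$ is the ring of functions on $(T^\vee\times\mathfrak h)/W$. The group $\Gamma$ acts on $\xcoch(S)\cong\xcoch(T)$ through a subgroup $W^!\subset W$. Let $\mathrm{DR}_W$ be the diagonal coinvariant ring, the quotient of $\Sym(\mathfrak h\oplus\mathfrak h^*)$ by the ideal generated by the $W$-invariants of positive degree.

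\begin{cor}\label{c:DR}
Let $G$ be split and let $S_0$ be the maximal split subtorus of $S$.
\begin{enumerate}
\item The module $\upH_*^{S_0}(\Spr_\gamma,\Ql)$ is supported scheme-theoretically on the reduced image of $(T^\vee\times\mathfrak h)^{W^!}$ in $(T^\vee\times\mathfrak h)/W$.
\item Consider a subquotient of $\upH_*(\Spr_\gamma,\Ql)$, for the actions of $\HH$ and $\pi_0(LS)$, on which $\pi_0(LS)$ acts by a character $\kappa\in(T^\vee)^{W^!}$. Then $\cZ$ acts on it by evaluation at $(\kappa,0)$. If $\kappa=1$, then $\HH$ acts on it through $\mathrm{DR}_W\rtimes W$.
\end{enumerate}
\end{cor}

Diagonal coinvariants have been related to particular homogeneous affine Springer fibers, see \cite{CO,BL}. For unramified $\gamma$ whose fiber has pure homology, the actions in question can be computed by localization \cite{GKM}. Corollary \ref{c:DR} needs neither homogeneity nor purity.

\begin{remark}\label{r:sharp}
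(1) For split $G$ the ring $\cZ$ cannot be enlarged. If $\gamma\in T(\cO)$ has regular reduction, then $\upH^T_*(\Spr_\gamma,\ZZ_\ell)$ is $\HH\otimes\ZZ_\ell$, with the centralizer acting by left multiplication and $\HH$ by right multiplication. Only central elements of $\HH$ act by left multiplications.

(2) Semisimplicity of $\gamma$ cannot be dropped. The centralizer of a regular nilpotent $\gamma\in\mathfrak{gl}_2(F)$ shifts $\pi_0(\Fl)=\ZZ$ by even integers. The central element $e^{(1,0)}+e^{(0,1)}$ takes the class of a point to a class of degree $2$ in the adjacent component.

(3) For non-split $G$, the center of $\HH$ can be larger than $r(\cZ)$. Corollary \ref{c:center} covers its whole degree zero part. We make no assertion about central elements of positive degree outside $r(\cZ)$.
\end{remark}

\subsection{Idea of the proof}
An element of $\HH$ acts by pulling back to a Hecke correspondence and then applying a trace map, which we call a transfer. We move the point of modification away from the closed point of $\Spec\cO$. At the new point $G$ and $S$ are split, and there we attach to $z\in\cZ$ a transfer which is a weighted sum over the fixed points of $S$. Then we specialize this transfer and compute the result in two ways. For fixed $\gamma$ it is $\sigma_S(z)$. On the other hand, it is the restriction of a transfer defined for all Higgs fields at once. Such a transfer is determined by what it does when $\gamma$ has regular reduction, and this identifies it with $r(z)$.

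Moving the point of modification is Gaitsgory's idea \cite{Ga}, and Yun \cite{Yun} applied it to Conjecture \ref{conj} on the Hitchin moduli stack. Transfers are a form of the convolution algebras of \cite{Va,BFN}. In \cite{BFN}, specialization of such classes is used to prove commutativity, and $(T^\vee\times\mathfrak h)/W$ appears as the Coulomb branch of the adjoint representation. In mixed characteristic we move the point by means of the Beilinson--Drinfeld Grassmannians of \cite{SW,AGLR}; related fixed point calculations occur in \cite{HKW}. The towers in \S\ref{ss:tower} are modeled on the gallery varieties of \cite{GL}.

\subsection{Convention}
In mixed characteristic, all schemes and stacks over $k$ are replaced by their perfections, and words such as smooth and projective are understood accordingly. Sheaves have coefficients in $\Lambda=\ZZ_\ell$ or $\ZZ/\ell^e$, and all functors on sheaves are derived. We fix an isomorphism $\ZZ_\ell(1)\cong\ZZ_\ell$ over $k$. Coefficients in $M$ are obtained by applying $\otimes^{\mathbf L}_{\ZZ_\ell}M$ to the complexes of chains or cochains of finite type pieces. The results we use from the theory of diamonds are stated in Appendix \ref{app}.

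\subsection{Notations for $G$}\label{ss:G}
The group $G$ is quasi-split, so $T$ is a maximal torus. Let $\cG$ be the Iwahori group scheme of an alcove in the apartment of $A$, so that $\bI=L^+\cG$. We have
\[
\tilW=\xcoch(T)_\Gamma\rtimes W_0=W_{\mathrm{aff}}\rtimes\Omega,\qquad W_0=W^\Gamma,\quad \Omega=\pi_1(G)_\Gamma=\pi_0(\Fl).
\]
A split $F$-torus and its models over $\cO$ and $k$ are denoted by the same letter. The $k$-torus is embedded in the loop group by constants, or by Teichm\"uller lifts. The $k$-torus $A$ is the reductive quotient of $\bI$.

Let $E/F$ be a finite Galois extension splitting $S$. We normalize the Kottwitz isomorphism $\xcoch(S)_\Gamma\cong\pi_0(LS)$ (see \cite{Ko,PR,Zhu}) so that $\bar\mu$ is the component of $\Nm_{E/F}\mu(\varpi_E)$, for any uniformizer $\varpi_E$ of $E$. The inclusion $\xcoch(T)_\Gamma\subset\tilW$ is normalized in the same way.

For a smooth group scheme $L$, let $V_L$ be $L$ in the group case and $\Lie L$ in the Lie algebra case, with the adjoint action. Put $\cV=V_\cG$. An element $t$ of a torus, or of its Lie algebra, is {\em regular} if $\alpha(t)\neq1$, respectively $d\alpha(t)\ne0$, for all roots $\alpha$. Our assumption in the Lie algebra case is that $V_A(k)$ contains regular elements. It holds if $\mathrm{char}(k)\ne2$, because $\langle\alpha,\alpha^\vee\rangle=2$.

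Fix a closed embedding $\rho$ of $\cG$ in a general linear group over $\cO$. Let $\Fl^m\subset\Fl$ be the set of $g\bI$ such that $\varpi^m\rho(g)^{\pm1}$ are integral. It is a finite union of Schubert varieties, and is projective \cite{PR,BS}. Put $\Spr^m_\gamma=\Spr_\gamma\cap\Fl^m$, with the reduced structure.

\section{Local Springer action}\label{s:loc}

In this section we construct the action of $\HH$, in a form which allows us to recognize a given operator as coming from $\HH$.

\subsection{Transfers}
Let $p:Z\to U$ be proper. A {\em transfer} of degree $d$ for $Z$ over $U$ is a morphism $p_*\Lambda\to\Lambda[d]$ in the derived category of $U$. A section $e$ of $p$ gives a transfer $[e]$ of degree $0$, namely restriction to $e$.

By proper base change, a transfer can be pulled back along any map $U'\to U$. It can be pushed forward along a map $Z\to Z'$ of proper $U$-spaces, and multiplied by a cohomology class of $Z$ or of $U$. Transfers for $Z'\to Z$ and for $Z\to U$ can be composed.

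\begin{lemma}\label{l:homotopy}
Let $U$ be a stack of finite type over an algebraically closed field and $P$ a connected variety. A transfer for $Z\times P$ over $U\times P$ has the same restriction to $U\times\{y\}$ for all closed points $y\in P$.
\end{lemma}

\begin{proof}
By adjunction and the K\"unneth formula, the transfer is a map $p_*\Lambda\to\mathrm R\Gamma(P,\Lambda)\otimes\Lambda_U[d]$. Its restriction at $y$ is the composite with the class of $y$ in $\Hom(\mathrm R\Gamma(P,\Lambda),\Lambda)=\Lambda$. This class does not depend on $y$.
\end{proof}

\subsection{The Grothendieck--Springer trace}\label{ss:trace}
Let $L$ be a connected reductive group over an algebraically closed field, and $Q$ a parabolic subgroup containing a maximal torus $T_L$. Assume that $V_{T_L}$ has regular elements. The map
\begin{equation}\label{GS}
\pi:[V_Q/Q]\to[V_L/L]
\end{equation}
is a proper map between smooth stacks of dimension zero. Thus $\pi^!\Lambda=\Lambda$, and adjunction gives a transfer $\tr:\pi_*\Lambda\to\Lambda$. Over the regular semisimple locus $\pi$ is finite \'etale and $\tr$ is the sum over the fibers. This property characterizes $\tr$, since $\Hom(\pi_*\Lambda,\Lambda)=\Lambda$.

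\begin{lemma}\label{l:fixed}
For every $t\in V_{T_L}$, the pull-back of $\tr$ to $[\{t\}/T_L]$ is $\sum_v[v]$, where $v$ runs over the $T_L$-fixed points of $L/Q$.
\end{lemma}

\begin{proof}
We may take $\Lambda=\ZZ_\ell$. The statement is clear for regular $t$. In general the pull-back is a class in $\upH_0^{T_L}(\pi^{-1}(t))$. By Lemma \ref{l:homotopy} with $P=V_{T_L}$, its image in $\upH_0^{T_L}(L/Q)$ is independent of $t$, hence equals $\sum[v]$.

The fiber $\pi^{-1}(t)$ meets each Bruhat cell in an affine space, the product of those root groups of the cell which centralize $t$. So its equivariant homology is free over $\upH^*(BT_L)$. By the localization theorem, it injects into the equivariant homology of $L/Q$.
\end{proof}

\subsection{Hecke correspondences}\label{ss:hecke}
A {\em pair} over an $\cO$-algebra $B$ is a $\cG$-torsor $\cE$ on $\Spec B$ with a section $\varphi$ of $\cE\times^{\cG}\cV$. Let $\delta\in B$ be a non-zero-divisor. A {\em modification along $\delta$} of $(\cE,\varphi)$ is a pair $(\cE',\varphi')$ with an isomorphism to $(\cE,\varphi)$ over $B[1/\delta]$. It is {\em $m$-bounded} if the associated vector bundles satisfy
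\[
\delta^m\rho(\cE)\subset\rho(\cE')\subset\delta^{-m}\rho(\cE).
\]
An automorphism $g$ of the pair over $B[1/\delta]$ defines a modification with $(\cE',\varphi')=(\cE,\varphi)$. We denote it again by $g$.

Let $\cM=[L^+\cV/\bI]$ be the stack of pairs on the formal disc, and let $\Hk^m$ classify a pair with an $m$-bounded modification along $\varpi$. Let $p,q:\Hk^m\to\cM$ record the original and the modified pair. The map $p$ is proper, being closed in an $\Fl^m$-bundle. For $U\to\cM$, write $\Hk^m_U\to U$ for the base change of $p$.

For $n$ large compared with $m$, the map $p$ is pulled back from the finite type stack of pairs modulo $\varpi^n$. The modified pair modulo any given power of $\varpi$ is also defined at a finite level. All constructions with $\cM$ are made at a sufficiently high level $n$, which we omit from the notation. Transfers are identified with their images under increasing $n$ and $m$.

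The {\em convolution} $\tau*\tau'$ of two transfers over $\cM$ is obtained by composing $\tau$ with the pull-back of $\tau'$ along $q$, and pushing forward along the composition of modifications.

Let $X=\Spr_\gamma$, and let $S_0\subset A$ be a subtorus centralizing $\gamma$. There is a tautological map $[X/S_0]\to\cM$, and $\Hk^m_X$ is, up to nilpotents, the set of $(g\bI,g'\bI)\in X\times X$ with $g^{-1}g'\bI\in\Fl^m$. Write $X^b=\Spr^b_\gamma$, with structure map $\epsilon_b:[X^b/S_0]\to BS_0$. A transfer $\tau$ of degree $d$ for $\Hk^m$ over $[X^b/S_0]$ gives a morphism
\begin{equation}\label{operator}
\tau\circ q^*:\epsilon_{b+m,*}\Lambda\to\epsilon_{b,*}\Lambda[d].
\end{equation}
Convolution corresponds to composition of these morphisms. So transfers over $\cM$ act on the left on cohomology, and on the right on
\[
\upH_i^{S_0}(X,\Lambda)=\varinjlim_b\Hom(\epsilon_{b,*}\Lambda,\Lambda[-i]).
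\]
Since $q(p^{-1}(X\setminus X^{c+m}))\subset X\setminus X^c$, they also act on
\begin{equation}\label{Hc}
\upH^*_c(X,\Lambda)=\varinjlim_c\varprojlim_b\upH^*(X^b,X^b\setminus X^c;\Lambda).
\end{equation}
This is the usual compactly supported cohomology when $X$ is a scheme locally of finite type, as it is in Conjecture \ref{conj}.

\subsection{The transfers $\tau_w$}\label{ss:tauw}
Let $s$ be a simple affine reflection, $\cG_s$ the corresponding parahoric group scheme and $L_s$ its reductive quotient. Let $\cM_s$ be the stack of pairs for $\cG_s$. The map $\cM\to\cM_s$ is a base change of \eqref{GS} for a Borel subgroup of $L_s$. The closed substack $\cM\times_{\cM_s}\cM$ of the Hecke correspondence therefore carries the transfer
\[
\tau_s=\tr-[\text{diagonal}].
\]
An element $\omega\in\Omega$ normalizes $\cG$, and right translation by $\omega$ is a section $e_\omega$ of $p$. Put $\tau_\omega=[e_\omega]$. For $w\in\tilW$, choose a reduced expression $w=s_1\cdots s_l\omega$ and put $\tau_w=\tau_{s_1}*\cdots*\tau_{s_l}*\tau_\omega$. This transfer is supported on the modifications of relative position $\le w$.

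Let $\chi:\cM\to V_A$ be induced by $\bI\to A$, and let $\cM^{\rs}$ be the preimage of the regular elements. Over $\cM^{\rs}$, the stack $\cM\times_{\cM_s}\cM$ is an \'etale double cover. It is the union of the diagonal and a second section $e_s$, and $qe_s$ preserves $\cM^{\rs}$. Composing these sections, we get a section $e_w$ of $p$ over $\cM^{\rs}$, of relative position $w$.

It is the only modification in this position. Indeed, the root decomposition shows that $L^+\cV\cap{}^wL^+\cV\subset{}^vL^+\cV$ for every initial subword $v$ of the reduced expression. So a modification of position $w$ factors into modifications of positions $s_1,\dots,s_l,\omega$. Hence, up to nilpotents,
\begin{equation}\label{regular}
\Hk^m|_{\cM^{\rs}}=\bigsqcup_{w\bI\in\Fl^m}e_w(\cM^{\rs}),\qquad\tau_w|_{\cM^{\rs}}=[e_w].
\end{equation}
In particular, if $t\in V_A(\cO)$ has regular reduction, then $\Spr_t=\{v\bI\mid v\in\tilW\}$, and $e_w$ sends $v\bI$ to $vw\bI$.

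Let $Y$ be a $k$-scheme of finite type with an $\bI$-torsor, or let $Y=B\bI$. Put $\cM_Y=Y\times_{B\bI}\cM$. This is the space of all Higgs fields $\varphi$ on the given torsor.

\begin{prop}\label{p:free}
The transfers of all degrees for $\Hk^m$ over $\cM_Y$ form a free module over $\upH^*(Y)\otimes\upH^*(V_A)$, with basis $\{\tau_w\mid w\bI\in\Fl^m\}$.
\end{prop}

\begin{proof}
The module in question is $\upH^*(\Hk^m_{\cM_Y},p^!\Lambda)$. Let $Z_w$ be the locus of relative position $w$. It is a bundle over $Y$ with fiber
\[
\bI\times^{\bI\cap{}^w\bI}(L^+\cV\cap{}^wL^+\cV).
\]
By the root decomposition, both $Z_w$ and $\cM_Y$ are iterated affine space bundles over $Y\times V_A$. Their relative dimensions are equal by \eqref{regular}. Therefore the $!$-restriction of $p^!\Lambda$ to $Z_w$ is a local system of rank one in degree zero.

The transfer $\tau_w$ gives a section of this local system. The section is a generator over $\cM^{\rs}$ by \eqref{regular}, hence everywhere. So the cohomology of $Z_w$ with these coefficients is free over $\upH^*(Y)\otimes\upH^*(V_A)$ on the restriction of $\tau_w$.

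Now add the strata $Z_w$ one at a time, in an order refining the Bruhat order. In each long exact sequence, restriction to the open stratum $Z_w$ is surjective and is split by $\tau_w$. The proposition follows by induction.
\end{proof}

\subsection{The $\HH$-action}\label{ss:action}
Write a transfer over $\cM_Y$ as $\tau=\sum a_w\tau_w$. Let $\bar a_w\in\upH^*(Y)$ be the image of $a_w$ under the augmentation of $\upH^*(V_A)$. We call $\sum\bar a_ww$ the {\em symbol} of $\tau$. For $Y=B\bI$ it is an element of $\HH\otimes\Lambda$, and every element occurs.

The map $\chi$ takes finitely many values on $\Spr_\gamma$, because the characteristic polynomial of $\rho(\chi)$ is the reduction of that of $\rho(\gamma)$. So $\upH^{>0}(V_A)$ pulls back to zero on $[\Spr_\gamma/S_0]$. We conclude:
\begin{equation}\label{symbolonly}
\parbox{0.82\textwidth}{if $Y$ maps to $[\Spr_\gamma/S_0]$ and $\varphi:Y\to\cM_Y$ is the resulting section, then $\varphi^*\tau=\sum\bar a_w\,\varphi^*\tau_w$.}
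\end{equation}
For the same reason, the operator \eqref{operator} of a transfer over $\cM$ depends only on its symbol.

Take $\gamma=t\in V_A(\cO)$ with regular reduction, and $S_0=A$. A transfer over $\cM$ acts on functions $\psi:\tilW\to\upH^*(BA)$ by
\[
(\tau\psi)(v)=\sum_wv(\bar a_w)\,\psi(vw).
\]
This formula defines a faithful representation of $\HH\otimes\Lambda$. Hence the symbol of a convolution is the product of the symbols. We obtain, for every $\gamma$, a right action of $\HH$ on $\upH^{S_0}_*(\Spr_\gamma,M)$ and a left action on $\upH_c^*(\Spr_\gamma,M)$.

With $\Ql$-coefficients, $\tilW$ acts as in \cite{Lu,Yun}. Indeed, $\Omega$ acts by right translation. The reflection $s$ acts through the endomorphism $\pi^*\circ\tr-1$ of $\pi_*\Ql$, where $\pi$ is the map \eqref{GS} for $L_s$. On the regular semisimple locus this endomorphism is the deck transformation, so it is the Springer involution. Our conventions on sides and signs are those for which Theorem \ref{th:main} is a tautology when $G$ is a torus.

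We shall also need the following bound.

\begin{lemma}\label{l:bound}
Let $\gamma\in V_S(F)$ and let $D\subset S(F)$ be bounded. For every $b$ there is an $m$ such that every $g\in D$ is an $m$-bounded modification at every point of $\Spr^b_\gamma$. If $\gamma$ is regular, $m$ can be chosen independently of $b$.
\end{lemma}

\begin{proof}
We must bound the entries of $\rho(y^{-1}gy)^{\pm1}$ for $y\bI\in\Spr^b_\gamma$. The first claim is then clear.

If $\gamma$ is regular, its orbit is closed and $S$ has finite index in its stabilizer. So the map $S\backslash G\to V_G$, $y\mapsto\Ad(y^{-1})\gamma$, is finite. Every regular function on $S\backslash G$ is thus integral over $F[V_G]$, and is bounded on the set of $y$ with $\Ad(y^{-1})\gamma\in\cV(\cO)$. The entries in question lie in $F[S]\otimes F[S\backslash G]$, which proves the second claim.
\end{proof}

\section{Hecke modification at a moving point}\label{s:move}

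In this section $\Lambda=\ZZ/\ell^e$. All constructions are compatible with change of $e$.

\subsection{The base}
In equal characteristic, let $C$ be an algebraic closure of $F$ and let $\Delta=\Spec\cO_C$. A test object is an affine scheme $\Spec R\to\Delta$. Put
\[
\cA(R)=R\otimes_{k[[x]]}k[[x,\varpi]],\qquad\cA(\Delta)=\cA(\cO_C),
\]
where $x$ acts on $R$ as the element $\varpi\in\cO_C$. These rings are $\cO$-algebras through the variable $\varpi$ of the second factor. We write $C^\flat=C$, $a^\flat=a$ and $[a]=a\otimes1$.

In mixed characteristic, let $C$ be a completed algebraic closure of $F$, with tilt $C^\flat$, and let $\Delta=\Spd\cO_C=\Spd\cO_{C^\flat}$. A test object is an affinoid perfectoid $\Spa(R,R^+)\to\Delta$. Let $\pi_R$ be a pseudo-uniformizer of $R$, and let $\WW$ denote the $\cO$-Witt vectors. Put
\[
\cA(R)=\WW(R^+)\big[1/[\pi_R]\big],\qquad\cA(\Delta)=\WW(\cO_{C^\flat}).
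\]
Here $[\,\cdot\,]$ is the Teichm\"uller lift. For $a\in\cO_C$, we choose $a^\flat\in\cO_{C^\flat}$ with $(a^\flat)^\sharp=a$.

In both cases, let $\eta$ and $0$ be the generic and the closed point of $\Delta$, and put
\[
\xi=\varpi-[\varpi^\flat]\in\cA(\Delta).
\]
The ring $\cA(\Delta)$ is local, and $\cA(\Delta)/\xi=\cO_C$. The elements $\varpi$ and $\xi$ are non-zero-divisors in every $\cA(R)$. Over $0$ they are equal, and over $\eta$ they generate the unit ideal.

The $\xi$-adic completion $\cB$ of $\cA(C^\flat)$ is a complete discrete valuation ring with uniformizer $\xi$ and residue field $C$. It is $C[[\xi]]$ or $B^+_{\mathrm{dR}}(C)$. It contains $F$, and hence contains $F^s\subset C$ by Hensel's lemma. Thus $\cG_\cB=G_\cB$ is split reductive, and all $F$-tori split over $\cB$.

\subsection{Families}\label{ss:families}
A {\em family} is a reduced projective $k$-scheme $Y$ with a map to $[\Fl/A]$. It carries an $\bI$-torsor. Suppose that $S_0\subset S\cap A$ and $\gamma\in V_S(F)$. The family is {\em of type $(S,S_0,\gamma)$} if we are given a lift $Y\to[\Spr_\gamma/S_0]$.

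Let $Y_\Delta$ be $Y\times_k\Delta$ in equal characteristic and $Y^\diamondsuit\times_{\Spd k}\Delta$ in mixed characteristic. Locally on any test object over $Y_\Delta$, there is a canonical $\cG$-torsor $\cE$ over $\cA(R)$, with a reduction to $A$ over $\cA(R)[1/\varpi]$. In equal characteristic it is obtained by Beauville--Laszlo gluing, since the $\varpi$-adic completion of $\cA(R)$ is $R[[\varpi]]$. In mixed characteristic, an $R$-point of the projective scheme $Y$ comes, locally on $\Spa(R,R^+)$, from a unique $R^+$-point. This gives a torsor over $\WW(R^+)$, with a reduction to $A$ after inverting $\varpi$.

If $Y$ is of type $(S,S_0,\gamma)$, the same construction gives a pair $(\cE,\varphi)$ over $\cA(R)$. Over $\cA(R)[1/\varpi]$ it is induced from an $S_0$-torsor, and $\varphi$ is given by $\gamma$.

Let $\cM_{Y,\Delta}\to Y_\Delta$ classify all Higgs fields on $\cE$ modulo $\xi^n$, for $n$ large. It is smooth over $Y_\Delta$, and its special fiber is $\cM_Y$. A family of type $(S,S_0,\gamma)$ has a section $\varphi:Y_\Delta\to\cM_{Y,\Delta}$.

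For $\delta\in\{\varpi,\xi,\varpi\xi\}$, let $\Hk^m_\delta$ classify $m$-bounded modifications along $\delta$ of a given pair over the $\delta$-adic completion of $\cA(R)$. The space $\Hk^m_\xi$ is defined over $\cM_{Y,\Delta}$. All three spaces are defined over $Y_\Delta$ if $Y$ is of type $(S,S_0,\gamma)$. They are proper over these bases (\S\ref{a:proper}). Gluing gives a map $\Hk^m_\xi\to\Hk^m_{\varpi\xi}$ over $Y_\Delta$, and
\begin{equation}\label{factor}
\Hk^m_{\varpi\xi}|_0=\Hk^{2m}_Y,\qquad
\Hk^m_{\varpi\xi}|_\eta=\Hk^m_\varpi|_\eta\times_{Y_\eta}\Hk^m_\xi|_\eta .
\end{equation}
The space $\Hk^m_\varpi$ is the base change of $\Hk^m_Y$ from $k$ to $\Delta$.

\subsection{Specialization}\label{ss:sp}
Let $U$ be $Y_\Delta$ or $\cM_{Y,\Delta}$, and let $j:U_\eta\to U$ be the inclusion. By Lemma \ref{l:acyclic}, $\Lambda=j_*\Lambda$ on $U$. So for every proper $p:Z\to U$ we have
\[
\Hom_U(p_*\Lambda,\Lambda[d])=\Hom_{U_\eta}(j^*p_*\Lambda,\Lambda[d]).
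\]
In other words, a transfer $\theta$ over $U_\eta$ extends uniquely to $U$. We denote by $\spe(\theta)$ the restriction of this extension to the special fiber. For the spaces above, it is a transfer between $k$-schemes; in mixed characteristic this uses \S\ref{a:diamonds}(2).

By uniqueness, $\spe$ commutes with pull-back along maps between such spaces $U$, with push-forward in $Z$, and with multiplication by $\upH^*(Y)$. For a section $e$ of $p$ over all of $U$, we have $\spe[e_\eta]=[e_0]$.

\subsection{A basis of $\cZ$}\label{ss:basis}
Consider the apartment $\xcoch(T)\otimes\mathbb R$ of the split group $G$ over $\cB[1/\xi]$. We normalize it so that $\mu\in\xcoch(T)$ is fixed by $\mu(\xi)G(\cB)\mu(\xi)^{-1}$, and give it a $W$-invariant Euclidean norm.

Let $\lambda\in\xcoch(T)$ be dominant, with stabilizer $W_\lambda$. Subdivide the segment $[0,\lambda]$ at points $0=\nu_0,\nu_1,\dots,\nu_l=\lambda$ so that each open piece lies in a facet. For $\lambda=0$ take $l=1$, with the point $0$ as the only piece. Let $\cK_i$ be the parahoric $\cB$-group scheme of $\nu_i$, and $\cJ_i$ that of the $i$th open piece. Let $W(\cK_i)$ and $W(\cJ_i)$ be their Weyl groups, which act on the apartment by isometries.

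A {\em folded path} is an element
\[
\mathbf w=(w_0,\dots,w_{l-1})\in W(\cK_0)\times^{W(\cJ_1)}W(\cK_1)\times^{W(\cJ_2)}\cdots W(\cK_{l-1})/W(\cJ_l).
\]
It determines, and is determined by, the broken line whose $i$th piece is $w_0\cdots w_{i-1}[\nu_{i-1},\nu_i]$. This line starts at $0$, has length $|\lambda|$, and ends at a point $\mu(\mathbf w)\in\xcoch(T)$. For $f\in(\Sym\xch(T))^{W_\lambda}$ put
\[
z_{\lambda,f}=\sum_{\mathbf w}w_0(f)\,e^{\mu(\mathbf w)}.
\]
The group $W=W(\cK_0)$ permutes the folded paths, so $z_{\lambda,f}\in\cZ$.

We have $|\mu(\mathbf w)|\le|\lambda|$, with equality only for the straight paths $[0,w\lambda]$. Hence $z_{\lambda,f}$ is $\sum_{w\in W/W_\lambda}w(fe^\lambda)$ plus terms with $|\mu|<|\lambda|$. Let $f$ run over a homogeneous basis of $(\Sym\xch(T))^{W_\lambda}$ for each $\lambda$. By induction on the norm, the $z_{\lambda,f}$ form a $\ZZ$-basis of $\cZ$.

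\subsection{The transfers $\theta_z$}\label{ss:tower}
Let $Y$ be a family and $z=z_{\lambda,f}$ a basis element. We construct a tower
\[
Z_l\to\cdots\to Z_1\to Z_0=\cM_{Y,\eta}
\]
such that $Z_i$ carries a pair for the group $\cK_i$. On $Z_0$ it is the universal pair. Let $Z_i\to Z_{i-1}$ classify the reductions of the $\cK_{i-1}$-pair to $\cJ_i$, and induce such a reduction from $\cJ_i$ to $\cK_i$. As before, Higgs fields are only needed modulo a large power of $\xi$. Since $\cK_l=\lambda(\xi)\cK_0\lambda(\xi)^{-1}$, right translation by $\lambda(\xi)$ turns the last pair into a modification of the first. This gives a map $Z_l\to\Hk^m_\xi|_\eta$ for some $m$ depending only on $\lambda$.

The map $Z_i\to Z_{i-1}$ is a base change of \eqref{GS}. Here $L$ is the reductive quotient of $\cK_{i-1}$, a group over $C$ with maximal torus $T$, and $Q$ is the image of $\cJ_i$. The regularity hypothesis of \S\ref{ss:trace} holds: either $C$ has characteristic zero, or $C\supset k$ and every root of $T$ restricts to a root of $A$. So every step of the tower carries a transfer $\tr$.

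In the first step $L=G_C$, and $Q=Q_\lambda$ has Weyl group $W_\lambda$. There is a class $c(f)\in\upH_T^*(G_C/Q_\lambda,\ZZ_\ell)$ whose restriction to each fixed point $w$ is $w(f)$. Indeed, $f$ defines such a class on the full flag variety, as a polynomial in Chern classes. After inverting $\ell$, this class comes from $G_C/Q_\lambda$, because $f$ is $W_\lambda$-invariant. Pull-back from $G_C/Q_\lambda$ maps the Schubert basis to part of the Schubert basis, so the class comes from $G_C/Q_\lambda$ integrally.

Over $\eta$ the element $\varpi$ is invertible modulo $\xi$, so $\cE$ modulo $\xi$ has a reduction to $A\subset T$. Thus $Z_1$ maps to $[T\backslash G_C/Q_\lambda]$, and $c(f)$ pulls back to the tower. Define $\theta_{z,Y}$ by composing the $l$ traces, multiplying by $c(f)$, and pushing forward to $\Hk^m_\xi|_\eta$. Extend the definition linearly to all $z\in\cZ$. These transfers over $\cM_{Y,\eta}$ are compatible with maps of families.

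\begin{prop}\label{p:generic}
Let $Y$ be of type $(S,S_0,\gamma)$, and write $z=\sum_{\mu\in\xcoch(S)}f_\mu e^\mu$. Then, as transfers for $\Hk^m_\xi$ over $Y_\eta$,
\[
\varphi^*\theta_{z,Y}=\sum_\mu f_\mu|_{S_0}\cdot[\mu(\xi)].
\]
Here $f_\mu|_{S_0}\in\upH^*(Y)$ is the characteristic class of the $S_0$-torsor on $Y$.
\end{prop}

\begin{proof}
We may take $z=z_{\lambda,f}$. Over $\eta$, the $\xi$-adic completion of the pair is induced from the $S_0$-torsor and the element $\gamma\in V_S(\cB)$. Both $S$ and $T$ are maximal tori of the connected group $Z_G(S_0)$. So $S=gTg^{-1}$ for some $g\in Z_G(S_0)(F^s)\subset G(\cB)$.

The element $g$ identifies our pair with the one defined by $\Ad(g^{-1})\gamma\in V_T(\cB)$. It acts trivially on $\upH_{S_0}^*(G_C/Q_\lambda)$, since $Z_G(S_0)$ is connected. Thus we may assume that $S=T$ and $\gamma\in V_T(\cB)$.

Now each partial path $(w_0,\dots,w_{i-1})$ defines a section of $Z_i$ over $Y_\eta$. Along this section the $\cK_i$-pair is induced from a $T$-torsor and a $W$-conjugate of $\gamma$. Its classifying map to $[V_L/L]$ therefore factors through $[\{t\}/T]$ for some $t\in V_T(C)$. By Lemma \ref{l:fixed}, the next trace restricts along this section to the sum over the continuations of the path.

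By induction, the composite of the traces is the sum of the sections given by the folded paths $\mathbf w$. Such a section maps to the modification $\mu(\mathbf w)(\xi)$, and $c(f)$ restricts on it to $w_0(f)|_{S_0}$. Summing over $\mathbf w$ gives the formula.
\end{proof}

\section{Proof of the main theorem}

Fix a homogeneous $z\in\cZ$. For a family $Y$, put $\tau_{z,Y}=\spe(\theta_{z,Y})$. This is a transfer for $\Hk^m$ over $\cM_Y$, with $m$ depending only on $z$. It is compatible with maps of families.

The groups of transfers over $\cM_Y$ and over $Y$ with coefficients in $\ZZ/\ell^e$ are finite. So we may pass to the limit in $e$, both in the definition of $\tau_{z,Y}$ and in identities between transfers. From now on $\tau_{z,Y}$ has coefficients in $\ZZ_\ell$. The next two propositions compute it in two ways.

Let $E\subset C$ be a finite Galois extension of $F$ splitting $S$, with uniformizer $\varpi_E$. For $\mu\in\xcoch(S)$, put $g_\mu=\Nm_{E/F}\mu(-\varpi_E)\in S(F)$. It lies in the component $\bar\mu$.

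\begin{prop}\label{p:centralizer}
Let $Y\to[\Spr^b_\gamma/S_0]$ be a family of type $(S,S_0,\gamma)$. For $m$ large, we have an equality of transfers for $\Hk^m_Y$ over $Y$:
\[
\varphi^*\tau_{z,Y}=\sum_\mu f_\mu|_{S_0}\cdot[g_\mu].
\]
The integer $m$ depends on $Y$ only through $b$. If $\gamma$ is regular, it does not depend on $b$.
\end{prop}

\begin{proof}
We work modulo $\ell^e$. The sections $\mu(\xi)$ in Proposition \ref{p:generic} need not extend over $Y_\Delta$. We replace them by sections of $\Hk_{\varpi\xi}$ which do extend and which define the same transfers over $\eta$.

{\em Step 1: the sections.} Put
\[
u=[\varpi_E^\flat]-\varpi_E\in\cA(\Delta)\otimes_\cO\cO_E.
\]
Its norm to $\cA(\Delta)$ is $\Phi([\varpi_E^\flat])$, where $\Phi$ is the Eisenstein minimal polynomial of $\varpi_E$. Modulo $\xi$ this is $\Phi(\varpi_E)=0$. At the point $0$ it becomes the uniformizer $\Phi(0)$ of $\cO$, while $\xi$ becomes $\varpi$. Since $\cA(\Delta)$ is local, the norm of $u$ is a unit times $\xi$. We may therefore define
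\[
\tilde g_\mu=\Nm_{E/F}\mu(u)\in S\big(\cA(\Delta)[1/\varpi\xi]\big).
\]
It commutes with $S_0$ and with $\gamma$. So it is an automorphism of $(\cE,\varphi)$ after inverting $\varpi\xi$, and defines a modification along $\varpi\xi$ over all of $Y_\Delta$. Its special fiber is $g_\mu$.

{\em Step 2: their generic fibers.} We compute the two components of $\tilde g_\mu$ in \eqref{factor}. We have $\cB\otimes_FE=\prod_{\Gal(E/F)}\cB$. The component of $u$ indexed by $\iota\ne1$ has residue $\varpi_E-\iota(\varpi_E)\neq0$, so it is a unit. By Step 1, the component indexed by $1$ is then a unit times $\xi$. Hence $\tilde g_\mu\in\mu(\xi)S(\cB)$, and the modification along $\xi$ is $\mu(\xi)$.

For the other component, consider the morphism over $k$
\[
h_\mu:P=\mathbb G_m\times\mathbb A^1\to LS,\qquad(\alpha,\beta)\mapsto\Nm_{E/F}\mu([\alpha]-[\beta]\varpi_E).
\]
The modification along $\varpi$ is the value of $h_\mu$ at the point $(\varpi_E^\flat,1)\in P(C^\flat)$. Note that $h_\mu(1,0)=1$.

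{\em Step 3: bounds.} Apply Lemma \ref{l:bound} to the bounded set formed by the $g_\mu$ and the $h_\mu(P(k))$, for the finitely many $\mu$ with $f_\mu\neq0$. Enlarge the resulting $m$ so that it also bounds $\theta_{z,Y}$ and the $\mu(\xi)$. Then $h_\mu$ is a section of $\Hk_Y^m\times P$ over $Y\times P$. Boundedness can be checked at geometric points, so $\tilde g_\mu$ is a section of $\Hk^m_{\varpi\xi}$ over $Y_\Delta$.

{\em Step 4: comparison.} By Lemma \ref{l:homotopy} over the field $C^\flat$, we have $[h_\mu(\varpi_E^\flat,1)]=[1]$ as transfers for $\Hk^m_Y\otimes_kC^\flat$. Pull this identity back to $Y_\eta$, and push it forward along the map $y\mapsto(y,\mu(\xi))$ into the product \eqref{factor}. By Step 2, we get
\[
[\tilde g_\mu]=[(1,\mu(\xi))]\quad\text{over }Y_\eta.
\]
By Proposition \ref{p:generic}, the push-forward of $\varphi^*\theta_{z,Y}$ to $\Hk^m_{\varpi\xi}|_\eta$ is therefore $\sum f_\mu|_{S_0}[\tilde g_\mu]$. Now apply $\spe$. By \S\ref{ss:sp} and Step 1, we obtain the required identity for $\Hk^{2m}_Y$.
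\end{proof}

For a split torus $D$ with a basis of characters, put $\cU_N(D)=(\mathbb A^{N+1}\setminus0)^{\dim D}$. The torus $D$ acts freely on it with projective quotient, and its reduced cohomology vanishes in degrees $\le2N$.

\begin{prop}\label{p:symbol}
Let $Y=\Fl^b\times^A\cU_N(A)$ with $2N\ge\deg z$. The symbol of $\tau_{z,Y}$ is the pull-back of $r(z)$ along $Y\to B\bI$.
\end{prop}

\begin{proof}
Let $\sum\bar a_ww$ be the symbol. Write $r(z)=\sum_\nu r_\nu\nu$, with $\nu\in\xcoch(T)_\Gamma$ and $r_\nu\in\Sym\xch(A)$. Put $r_w=0$ if $w$ is not a translation.

The variety $\Fl^b$ is paved by Schubert cells, and its $A$-fixed points are the points $v\bI$ in it with $v\in\tilW$. So $\upH^*_A(\Fl^b,\ZZ_\ell)$ is free over $\upH^*(BA,\ZZ_\ell)$, and restriction to the fixed points is injective. By the choice of $N$, it suffices to compare $\bar a_w$ and $r_w$ on each $Y_v=\{v\bI\}\times^A\cU_N(A)$. The class $r_w$ restricts there to $v(r_w)$.

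Choose $t\in V_A(\cO)$ with regular reduction. Then $Y_v$ is a family of type $(T,A,t)$. By \eqref{regular} and \eqref{symbolonly},
\[
\varphi^*\tau_{z,Y_v}=\sum_w\bar a_w|_{Y_v}\,[e_w],
\]
and the $[e_w]$ are linearly independent over $\upH^*(Y_v)$.

An element of $T(F)$ in the component $\nu$ takes $v\bI$ to $\nu v\bI$, so it defines the section $e_{v^{-1}\nu v}$. Proposition \ref{p:centralizer} therefore gives
\[
\varphi^*\tau_{z,Y_v}=\sum_\nu r_\nu\,[e_{v^{-1}\nu v}]=\sum_\nu v(r_\nu)\,[e_\nu].
\]
The last equality holds because $r(z)$ is $W_0$-invariant. Comparing coefficients proves the proposition.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:main}}
After conjugating by $G(F)$, we may assume that $S_0\subset A$. Choose a basis of $\xcoch(S_0)$ and extend it to a basis of $\xcoch(A)$. Then
\[
Y=\Spr_\gamma^b\times^{S_0}\cU_N(S_0)
\]
is a family of type $(S,S_0,\gamma)$, and it maps to the family $\Fl^b\times^A\cU_N(A)$.

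By Proposition \ref{p:symbol} and \eqref{symbolonly}, $\varphi^*\tau_{z,Y}$ is the pull-back to $Y$ of the transfer $\sum r_\nu\tau_\nu$ over $\cM$. Combining this with Proposition \ref{p:centralizer}, we obtain
\begin{equation}\label{final}
\sum_\nu r_\nu\,\tau_\nu=\sum_\mu f_\mu|_{S_0}\cdot[g_\mu]
\end{equation}
as transfers for $\Hk^m$ over $Y$, with $m$ independent of $N$.

For $N$ large, pull-back from $[\Spr^b_\gamma/S_0]$ to $Y$ is injective on transfers of the given degree, since its fibers $\cU_N(S_0)$ are acyclic up to degree $2N$. So \eqref{final} holds over $[\Spr_\gamma^b/S_0]$.

Now apply \eqref{operator}. The left side gives the action of $r(z)$, and the right side gives the action of $\sigma_S(z)$. They agree as morphisms in the derived category of $BS_0$ with $\ZZ_\ell$-coefficients. Dualizing, tensoring with $M$ and letting $b$ grow proves the statement on homology.

If $\gamma$ is regular, one value of $m$ works for all $b$. The two sides of \eqref{final} then induce the same maps on the system in \eqref{Hc}. This proves the statement on $\upH^*_c$. \qed

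\subsection{Proof of Corollary \ref{c:center}}
The elements of $\tilW$ with finite conjugacy class are the translations. So the center of $\ZZ[\tilW]$ is $\ZZ[\xcoch(T)_\Gamma]^{W_0}$. For split $G$ this is $r(\cZ^0)$, and we are done.

Suppose next that $G$ is adjoint. Then $\Gamma$ permutes the basis of fundamental coweights. So every dominant $\nu\in\xcoch(T)_\Gamma$ lifts to a dominant $\lambda\in\xcoch(T)$. The image under $r$ of the orbit sum of $e^\lambda$ contains $\nu$ with coefficient one. All its other terms have smaller pairing with the sum of the positive roots. By induction on this pairing, $r(\cZ^0)$ is again the whole center.

For general $G$ we may assume that $\Spr_\gamma\neq\emptyset$. Let $\gamma_{\ad}$ be the image of $\gamma$ for the adjoint group. The map $\Fl\to\Fl_{\ad}\times_{\Omega_{\ad}}\Omega$ is a universal homeomorphism on Schubert varieties. We claim that it identifies $\Spr_\gamma$ with $\Spr_{\gamma_{\ad}}\times_{\Omega_{\ad}}\Omega$.

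Indeed, let $y\in\Spr_\gamma$, and let $y'\in\Fl$ lie over $\Spr_{\gamma_{\ad}}$. Decompose $\gamma$ into toral and root components, using an apartment containing the alcoves of $y$ and $y'$. The toral component satisfies the condition for $y'$, because this is the same as the condition for $y$. The root components satisfy the conditions for $y'$, because $G$ and $G_{\ad}$ have the same root groups. This proves the claim. The identification respects the $\tau_s$, by the characterization of $\tr$ in \S\ref{ss:trace}, and it respects the right translations.

We may assume that the central element $z$ is supported on a single class $\omega\in\Omega$. By the adjoint case, its image acts on $\upH_*(\Spr_{\gamma_{\ad}},M)$ as a sum $\sum n_ig_i$, where each $g_i\in\pi_0(LS_{\ad})$ lies over the image of $\omega$ in $\Omega_{\ad}$.

The map $\pi_0(LS)\to\Omega$ is surjective, and the kernel of $\pi_0(LS_{\ad})\to\Omega_{\ad}$ is generated by the images of the coroots. So each $g_i$ lifts to an element $g_i'\in\pi_0(LS)$ over $\omega$. Decompose $\upH_*(\Spr_\gamma,M)$ according to $\Omega$. Both $z$ and $\sum n_ig_i'$ shift the index by $\omega$, and they induce the same maps between the summands. Hence they are equal as operators. \qed

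\subsection{Proof of Corollary \ref{c:DR}}
For $S_0$ maximal, the spectrum of $\Sym\xch(S_0)\otimes\Ql[\pi_0(LS)]$ is the reduced scheme $(T^\vee\times\mathfrak h)^{W^!}$, and \eqref{sigma} is restriction of functions to it. This gives (1).

For $S_0=1$, the map \eqref{sigma} is restriction to $(T^\vee)^{W^!}\times\{0\}$. This gives the first assertion of (2). Finally, the logarithm identifies the formal neighborhoods of $(1,0)\in T^\vee\times\mathfrak h$ and of $0\in\mathfrak h^*\times\mathfrak h$, compatibly with $W$. So the fiber of $T^\vee\times\mathfrak h$ over the image of $(1,0)$ in $(T^\vee\times\mathfrak h)/W$ is $\Spec\mathrm{DR}_W$. \qed

\appendix

\section{Sheaves and Hecke spaces over $\Delta$}\label{app}

Here $\Lambda=\ZZ/\ell^e$. In equal characteristic all spaces over $\Delta$ are schemes, and we use the usual proper and smooth base change theorems.

\subsection{Mixed characteristic}\label{a:diamonds}
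The spaces over $\Delta$ are small v-sheaves, with the derived categories of \'etale sheaves of \cite{Sch}. Smooth means separated and $\ell$-cohomologically smooth. We use the following results.
\begin{enumerate}
\item Direct image of bounded below complexes along a quasi-compact and quasi-separated map, in particular along a proper map, commutes with all base changes \cite[Proposition 17.6]{Sch}. Every direct image commutes with smooth base change \cite[Proposition 23.16]{Sch}. A separated smooth map of analytic adic spaces gives a smooth map of diamonds \cite[Proposition 24.4]{Sch}.
\item For a $k$-scheme $X$ of finite type, let $X^\diamondsuit$ be the sheaf $(R,R^+)\mapsto X(R)$. There is an exact pull-back functor from sheaves on $X$ to sheaves on $X^\diamondsuit$. It is fully faithful on derived categories, and commutes with pull-back and with proper direct image \cite[Propositions 27.1, 27.2, 27.4]{Sch}.
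\item For schemes of finite type over $C$ there is a similar functor, which commutes with pull-back and with proper direct image; see \cite[\S3.7]{Hu} and \cite[\S15, Proposition 27.5]{Sch}. It extends to quotient stacks by descent.
\end{enumerate}
By (3), the traces of \S\ref{ss:trace}, the identity of Lemma \ref{l:fixed} and the classes $c(f)$ can be pulled back to the towers of \S\ref{ss:tower}. The $A$-torsor modulo $\xi$ used there is obtained from the torsor on $Y$ through the multiplicative map $a\mapsto a^\sharp$. This map is an isomorphism on $\ell^e$th roots of unity. By the Kummer sequence, the two torsors have the same Chern classes.

By (1), the map $\cM_{Y,\Delta}\to Y_\Delta$ is smooth. Indeed, for $n=1$ it is locally given by the points of the smooth scheme $\cV$ with values in the untilt $\cA(R)/\xi$. Each further level is a torsor under a vector bundle.

\subsection{Properness}\label{a:proper}
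The Beilinson--Drinfeld Grassmannian of a parahoric group scheme, which classifies modifications of the trivial torsor along $\xi$, is ind-proper over $\Delta$. Its bounded parts are proper, and its special fiber is $\Fl$. See \cite[Theorem 2.19 and Lemma 3.1]{Ri} in equal characteristic, and \cite[Theorem 21.2.1]{SW} and \cite[\S4]{AGLR} in mixed characteristic. The condition that $\varphi$ extend to the modified torsor is closed. So $\Hk^m_\xi$ is proper, and the same holds for $\Hk^m_\varpi$.

The space $\Hk^m_{\varpi\xi}$ is separated, because equality of two modifications is a closed condition. In equal characteristic it is of finite type, as a bounded part of a Beilinson--Drinfeld Grassmannian with two points.

Consider the proper space which classifies a $2m$-bounded modification along $\xi$ followed by a $2m$-bounded modification along $\varpi$. The locus where the composite is $m$-bounded along $\varpi\xi$ is closed. By \eqref{factor}, this locus maps onto $\Hk^m_{\varpi\xi}$ on geometric points. Hence $\Hk^m_{\varpi\xi}$ is quasi-compact and universally closed over $Y_\Delta$, and so it is proper.

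\begin{lemma}\label{l:acyclic}
Let $Y$ be projective over $k$, let $U$ be smooth over $Y_\Delta$, and let $j:U_\eta\to U$ be the inclusion. Then $\Lambda\to j_*\Lambda$ is an isomorphism.
\end{lemma}

\begin{proof}
First let $U=\Delta$. In equal characteristic the claim is clear, since $\cO_C$ is strictly henselian and $C$ is algebraically closed.

In mixed characteristic it is the case of the trivial group in \cite[Proposition 6.12]{AGLR}. We recall the reason. The field $C^\flat$ is a completed algebraic closure of $k((x))$, where $x=\varpi^\flat$. We may make the smooth base change from $k$ to $K=k((y))$. Then $\Delta$ becomes the inverse limit of the open unit discs over $K$ with coordinates $x'$, as $k((x'))$ runs over the finite extensions of $k((x))$.

The preimage of a closed annulus $\epsilon'\le|x|\le\epsilon$ in each of these discs is a closed annulus. The transition maps multiply its geometric $\upH^1=\Lambda$ by the degree of the extension. So the limit annulus is geometrically acyclic. Letting $\epsilon'\to0$, we see that the cohomology of $\{0<|x|\le\epsilon\}$ over a finite extension $K'$ of $K$ is the Galois cohomology of $K'$. The stalk of $j_*\Lambda$ at the origin is the colimit of these complexes over $\epsilon$ and $K'$, which is $\Lambda$.

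Now consider the complexes $\mathcal F$ with $\mathcal F\cong j_*j^*\mathcal F$. This class is stable under smooth pull-back, direct image and homotopy limits. In particular the lemma holds when $Y$ is smooth.

In general, de Jong's theorem on alterations gives a proper hypercovering $\pi_\bullet:Y_\bullet\to Y$ by smooth projective schemes. By cohomological descent, $\Lambda_Y$ is the totalization of the complexes $\pi_{i,*}\Lambda$. These lie in degrees $\ge0$, so the same formula holds after pull-back to $Y_\Delta$. Each term belongs to our class, hence so does $\Lambda_{Y_\Delta}$. Smooth pull-back to $U$ finishes the proof.
\end{proof}

\begin{thebibliography}{AGLR}

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c co, T.~Richarz, {\em On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[BKV]{BKV} R.~Bezrukavnikov, D.~Kazhdan, Y.~Varshavsky, {\em A categorical approach to the stable center conjecture}, Ast\'erisque 369 (2015).

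\bibitem[BV]{BV} R.~Bezrukavnikov, Y.~Varshavsky, {\em Affine Springer fibers and depth zero $L$-packets}, arXiv:2104.13123.

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, {\em Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[BL]{BL} P.~Boixeda Alvarez, I.~Losev, {\em Affine Springer fibers, Procesi bundles, and Cherednik algebras}, arXiv:2104.09543.

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, {\em Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[CO]{CO} E.~Carlsson, A.~Oblomkov, {\em Affine Schubert calculus and double coinvariants}, arXiv:1801.09033.

\bibitem[Ga]{Ga} D.~Gaitsgory, {\em Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

\bibitem[GL]{GL} S.~Gaussent, P.~Littelmann, {\em LS galleries, the path model, and MV cycles}, Duke Math. J. 127 (2005).

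\bibitem[GKM]{GKM} M.~Goresky, R.~Kottwitz, R.~MacPherson, {\em Homology of affine Springer fibers in the unramified case}, Duke Math. J. 121 (2004).

\bibitem[HKW]{HKW} D.~Hansen, T.~Kaletha, J.~Weinstein, {\em On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).

\bibitem[Hu]{Hu} R.~Huber, {\em \'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[KL]{KL} D.~Kazhdan, G.~Lusztig, {\em Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).

\bibitem[Ko]{Ko} R.~Kottwitz, {\em Isocrystals with additional structure, II}, Compositio Math. 109 (1997).

\bibitem[Lu]{Lu} G.~Lusztig, {\em Affine Weyl groups and conjugacy classes in Weyl groups}, Transform. Groups 1 (1996).

\bibitem[NV]{NV} N.~Nissan, Y.~Varshavsky, {\em Witt affine Springer theory}, arXiv:2601.09798.

\bibitem[OY]{OY} A.~Oblomkov, Z.~Yun, {\em Geometric representations of graded and rational Cherednik algebras}, Adv. Math. 292 (2016).

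\bibitem[PR]{PR} G.~Pappas, M.~Rapoport, {\em Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).

\bibitem[Ri]{Ri} T.~Richarz, {\em Affine Grassmannians and geometric Satake equivalences}, Int. Math. Res. Not. (2016).

\bibitem[Sch]{Sch} P.~Scholze, {\em \'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, {\em Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.

\bibitem[Va]{Va} E.~Vasserot, {\em Induced and simple modules of double affine Hecke algebras}, Duke Math. J. 126 (2005).

\bibitem[Yun]{Yun} Z.~Yun, {\em The spherical part of the local and global Springer actions}, Math. Ann. 359 (2014); arXiv:1106.2259.

\bibitem[Zhu]{Zhu} X.~Zhu, {\em Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
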